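\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ham}{\mathcal{HAM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zs}{Z_{\mathrm s}}
\newcommand{\Ze}{Z_{\mathrm e}}

\title{The local resilience of Hamiltonicity\\ in random and pseudorandom digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Ghouila-Houri, the complete digraph stays Hamiltonian when an adversary deletes just under half of the in- and out-edges at each vertex. Ferber, Nenadov, Noever, Peter and \v Skori\'c showed that the random digraph $D(n,p)$ also has local resilience $1/2+o(1)$ when $p=\omega(\log^8n/n)$, and Montgomery extended this down to the hitting time of Hamiltonicity. We prove that in this whole range the resilience is $1/2+O(1/\sqrt{np})$.

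Our argument is deterministic and works for bounded degrees. If a $d$-regular digraph has second singular value $\lambda\le d/C$, then every spanning subdigraph with in- and out-degrees at least $(d+\lambda+1)/2$ is Hamiltonian. This is false with $(d+\lambda)/2$. For arbitrary $\lambda$, degrees $(d+\lambda)/2+o(d)$ suffice. In particular, regular graphs and digraphs with $\lambda\le(1-\eps)d$ and $d\ge d_0(\eps)$ are Hamiltonian, which confirms a folklore conjecture.
\end{abstract}

\section{Introduction}

A digraph is \emph{Hamiltonian} if some directed cycle visits all of its vertices. Recognising this property is $\mathcal{NP}$-complete, so most of the theory consists of sufficient conditions. The basic ones are due to Dirac \cite{Dirac} for graphs and to Ghouila-Houri \cite{GH} for digraphs: an $n$-vertex digraph is Hamiltonian once all its in- and out-degrees are at least $n/2$. This measures how much damage the complete digraph can withstand. Sudakov and Vu \cite{SV} began the study of the same question in sparse hosts.

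\begin{definition}[Local resilience]
For a digraph $G$, let $r(G,\ham)$ be the least $r$ such that $G$ can be made non-Hamiltonian by deleting, at every vertex, at most an $r$-fraction of the out-edges and at most an $r$-fraction of the in-edges.
\end{definition}

Lee and Sudakov \cite{LS} proved that the undirected random graph $G(n,p)$ has resilience $1/2+o(1)$ with high probability (w.h.p.) if $p=\omega(\log n/n)$. For the binomial random digraph $D(n,p)$, the same value was obtained by Hefetz, Steger and Sudakov \cite{HSS} for $p=\omega(\log n/\sqrt n)$, and by Ferber, Nenadov, Noever, Peter and \v Skori\'c \cite{FNNPS} for $p=\omega(\log^8n/n)$. The strongest result so far concerns the process $(D_M)$ in which the $n(n-1)$ possible edges arrive in random order. We write $\delta^0$ for the minimum of all in- and out-degrees.

\begin{theorem}[Montgomery \cite{Mont}]
For fixed $\beta>0$, w.h.p.\ every $D_M$ with $\delta^0(D_M)\ge1$ satisfies $|r(D_M,\ham)-1/2|\le\beta$.
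\end{theorem}

The range of densities here is best possible, but the resilience is located only up to an arbitrarily small constant. We reduce the error to the scale on which a typical degree fluctuates.

\begin{theorem}\label{thm:random}
There is a constant $C$ such that w.h.p.\ every $D_M$ with $\delta^0(D_M)\ge1$ satisfies
\[
|r(D_M,\ham)-1/2|\le C\sqrt{n/M}.
\]
In particular, if $np\ge\log n+\omega(1)$, then w.h.p.\ $r(D(n,p),\ham)=1/2+O(1/\sqrt{np})$.
\end{theorem}

For pseudorandom hosts we find the threshold exactly. An \emph{$(n,d,\lambda)$-digraph} has $n$ vertices, all in- and out-degrees equal to $d$, and an adjacency matrix whose second singular value is at most $\lambda$. Undirected $(n,d,\lambda)$-graphs are the symmetric case.

Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved the conjecture of Krivelevich and Sudakov \cite{KS} that $(n,d,\lambda)$-graphs with $\lambda\le d/C$ are Hamiltonian. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov \cite{DKL} extended this to spanning subgraphs of minimum degree $(1/2+\gamma)d$. Their $C$ is of tower type in $1/\gamma$, and they asked for the optimal dependence. A folklore conjecture, recorded in \cite{Muy}, says that $\lambda\le(1-\eps)d$ forces Hamiltonicity once $d\ge d_0(\eps)$. Brada\v c and Janzer \cite{BJ} proved this for polylogarithmic $d$, and M\"uyesser \cite{Muy} for $d\ge C\eps^{-6}\log^3n$. All these results are undirected.

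\begin{theorem}\label{thm:spectral}
There is a constant $C$, and for each $\eps>0$ there is $d_0(\eps)$, such that a spanning subdigraph $H$ of an $(n,d,\lambda)$-digraph is Hamiltonian in each of the following cases:
\begin{enumerate}[(a)]
\item $\lambda\le d/C$ and $\delta^0(H)\ge(d+\lambda+1)/2$;
\item $d\ge d_0(\eps)$ and $\delta^0(H)\ge(d+\lambda)/2+\eps d$.
\end{enumerate}
\end{theorem}

Part (a) shows that the optimal dependence in \cite{DKL} is $\Theta(1/\gamma)$. Part (b), applied to the host itself, proves the folklore conjecture and its directed version.

Neither bound can be lowered to $(d+\lambda)/2$, as a variant of an example in \cite{DKL} shows. Let $4\sqrt d\le\lambda\le d$ be integers with $d+\lambda$ even, and let $m$ be large and even. By \cite{Fri} there are $m$-vertex regular graphs of degrees $(d+\lambda)/2$ and $(d-\lambda)/2$ whose adjacency matrices $A$ and $B$ have all nontrivial eigenvalues in $[-2\sqrt d,2\sqrt d]$. Then $\left(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\right)$ defines a $(2m,d,\lambda)$-graph, and deleting the edges given by $B$ disconnects it.

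Both theorems rest on a criterion which asks only that Hall's condition hold with many edges to spare. For $d$ linear in $n$, it is essentially the robust outexpander theorem of K\"uhn, Osthus and Treglown \cite{KOT}. Call an $n$-vertex digraph a \emph{$(d,\alpha)$-expander} if all its in- and out-degrees are at most $d$ and
\[
e(X,Y)\ge\alpha d\min\{|X|,|Y|\}\qquad\text{for all vertex sets $X,Y$ with }|X|+|Y|\ge n.
\]

\begin{theorem}\label{thm:expander}
For every $\alpha>0$ there is $d_0$ such that every $(d,\alpha)$-expander with $d\ge d_0$ is Hamiltonian.
\end{theorem}

Two points remain open. We do not prove that the error in Theorem~\ref{thm:random} is attained, although by \cite{MSS} the resilience of the undirected $G(n,1/2)$ is at most $1/2-\Omega(1/\sqrt n)$. We also do not know whether the exact bound in (a) persists for all $\lambda\le(1-\eps)d$ and large $d$.

Like \cite{FNNPS,Mont}, we use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. The absorbers there, and the linking structures in \cite{DMMPS,Muy}, handle only $o(n)$ paths. Ours handles a linear number. It merges paths without controlling which is joined to which, and so it needs few connections between prescribed pairs. The set of possible endpoints is halved repeatedly, in the spirit of superconcentrators \cite{Pip} and of iterative absorption \cite{KKO}. Connections are found by the tree-growing method of \cite{FP,FFP}, with unused branches rolled back as in \cite{DKN}.

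Section~\ref{sec:tools} collects our tools. In Section~\ref{sec:main} we derive the three theorems from an Absorbing Lemma. Section~\ref{sec:connect} proves a Connecting Lemma, which Section~\ref{sec:absorb} uses to build the absorber.

\subsection{Notation and definitions}

Digraphs have no loops or parallel edges, but may contain both $uv$ and $vu$. For possibly intersecting sets $X,Y$, we write $e(X,Y)$ for the number of edges from $X$ to $Y$. For $\tau\in\{+,-\}$, $N^\tau(X)$ is the set of all $\tau$-neighbours (out- or in-neighbours) of vertices of $X$, and $d^\tau(v,Y)=|N^\tau(v)\cap Y|$. Taking one of the two sets to be a single vertex shows that a $(d,\alpha)$-expander has $\delta^0\ge\alpha d$, and so $n\ge\alpha d$.

A \emph{linear forest} is a union of vertex-disjoint directed paths, which may be single vertices. Each path has a \emph{start} and an \emph{end}, and these are its \emph{endpoints}.

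We often split each vertex into two \emph{half-vertices}, an out-copy and an in-copy, and view an edge $uv$ as joining the out-copy of $u$ to the in-copy of $v$. To \emph{contract} $uv$, delete these two half-vertices, combine the other halves of $u$ and $v$ into a new vertex, and discard a resulting loop. If contracting vertex-disjoint edges gives a Hamiltonian digraph, then the original digraph is Hamiltonian. Finally, $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

\section{Tools and preliminaries}\label{sec:tools}

\subsection{Probabilistic tools}

We use the following standard facts (see \cite{AS}). A binomial variable $X$ with mean $\mu$ satisfies
\begin{equation}\label{eq:chernoff}
\Pr[|X-\mu|\ge t]\le2e^{-t^2/(2\mu+t)}\qquad\text{and}\qquad\Pr[X\ge t]\le(e\mu/t)^t.
\end{equation}
For the local lemma, suppose that each event $A_i$ is mutually independent of the other events with indices outside $J_i$. If $\Pr[A_i]\le x_i\prod_{j\in J_i}(1-x_j)$ for some $x_i\in(0,1)$, then with positive probability no $A_i$ occurs.

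\begin{lemma}\label{lem:colour}
Let $1/d\ll1/k,\eta$. Consider a family of sets of size at most $d$, with no element in more than $4d$ of them. Then the elements can be $k$-coloured so that each set $R$ has $|R|/k\pm\eta d$ elements of each colour.
\end{lemma}

\begin{proof}
A random colouring fails for a given set with probability $e^{-\Omega(d)}$, and each set meets at most $4d^2$ others. Apply the local lemma.
\end{proof}

\subsection{Graph partitioning}

The next lemma shows that sparse subsets can inherit weak expansion, even when $d$ is constant. The proof applies the local lemma to connected sets, as in \cite{BL}, and encodes an arbitrary set by a small fingerprint, as in \cite{KW}.

\begin{lemma}\label{lem:partition}
Let $0<\alpha\le1/10$ and $\kappa=\alpha^2/100$, let $\rho_1,\dots,\rho_k>0$ have sum at most $1$, and let $d$ be sufficiently large. Every $n$-vertex $(d,\alpha)$-expander has disjoint vertex sets $W_1,\dots,W_k$ such that for all $i,j$ and $\tau$:
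\begin{enumerate}[\bfseries(W1)]
\item $|W_i|=(1\pm\alpha/10)\rho_in$;
\item $\alpha\rho_id/2\le d^\tau(v,W_i)\le2\rho_id$ for every vertex $v$;
\item if $X\subseteq W_i$, $Y\subseteq W_j$ and $d^\tau(x,W_j\setminus Y)\le\kappa\rho_jd$ for all $x\in X$, then
\[
|Y|/\rho_j\ge(1+\alpha/4)\min\{|X|/\rho_i,\;n/2\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\subseteq V$ and a sign $\tau$, let $N=N^\tau(S)$, and let $I$ be the set of vertices with fewer than $\alpha d/2$ $\tau$-neighbours outside $N$. Each vertex of $I$ has more than $\alpha d/2$ $\tau$-neighbours in $N$, so $|N|,|I|\le2d|S|/\alpha$. Put $\eta=\kappa\min_i\rho_i$. We first find sets $W_i$ with
\begin{equation}\label{eq:disc}
\bigl||R\cap W_i|-\rho_i|R|\bigr|\le\eta d|S|\qquad\text{for all }S,\tau,i\text{ and }R\in\{N,I\}.
\end{equation}

Call two vertices \emph{close} if their distance, ignoring directions, is at most $4$. Each vertex is close to at most $\Lambda=(2d)^5$ vertices. Both $N$ and $I$ are disjoint unions of the corresponding sets for the components of $S$ under closeness. It therefore suffices to treat connected $S$.

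Put each vertex into $W_i$ with probability $\rho_i$, independently for different vertices. Let $A_S$ be the event that \eqref{eq:disc} fails for $S$. By \eqref{eq:chernoff}, $\Pr[A_S]\le8ke^{-\alpha\eta^2d|S|/5}$. This event depends only on vertices within distance $2$ of $S$, so it is independent of all $A_{S'}$ such that no vertex of $S'$ is close to $S$.

Set $x_S=(4e\Lambda^2)^{-|S|}$. A vertex lies in at most $(e\Lambda)^s$ connected sets of size $s$, so the sum of $x_{S'}$ over the connected sets containing it is at most $1/(2\Lambda)$. The product in the local lemma is thus at least $e^{-|S|}$. For large $d$ we have $\Pr[A_S]\le x_Se^{-|S|}$, and \eqref{eq:disc} follows. Taking $S=\{v\}$ gives (W2).

Now let $X\subseteq V$. Build $S\subseteq X$ greedily, adding a vertex as long as some vertex of $X$ has at least $\alpha d/2$ $\tau$-neighbours outside the current $N^\tau(S)$. At the end $X\subseteq I$ and $d|S|\le2|N|/\alpha$. Taking $X=V$ gives (W1). For $X,Y$ as in (W3), we get from \eqref{eq:disc}
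\begin{equation}\label{eq:finger}
\frac{|X|}{\rho_i}\le|I|+\frac{\alpha}{50}|N|,\qquad
\frac{|Y|}{\rho_j}\ge\frac{|N\cap W_j|}{\rho_j}-\kappa d|S|\ge\Bigl(1-\frac\alpha{25}\Bigr)|N|.
\end{equation}
Take $I'\subseteq I$ of size $\min\{|I|,\lfloor n/2\rfloor\}$, and add $t=\max\{0,|N|-|I'|\}$ vertices of $N$ to $V\setminus N$. The expansion condition for $I'$ and this set gives $\alpha d|I'|\le\alpha d|I'|/2+td$. Hence $|N|\ge(1+\alpha/2)|I'|$. As $n$ is large, the first part of \eqref{eq:finger} now gives $\min\{|X|/\rho_i,n/2\}\le(1-\alpha/3)|N|$. Together with the second part, this proves (W3).
\end{proof}

\subsection{Online matchings}

The following is a form of a lemma of Feldman, Friedman and Pippenger \cite{FFP}. We include the short proof.

\begin{lemma}\label{lem:online}
Let $s\ge1$, and consider a bipartite graph with parts $S,W$ in which $|N(X)|\ge(1+\gamma)|X|$ for all $X\subseteq S$ with $|X|\le2s$. Call a matching $P$ \emph{good} if
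\[
f(X):=|N(X)\setminus V(P)|-|X\setminus V(P)|\ge0
\]
for all such $X$. The empty matching is good, and so is every subset of a good matching. If $P$ is good, $|P|<\gamma s$ and $x\in S$ is unmatched, then $P$ can be extended to a good matching by an edge at $x$.
\end{lemma}

\begin{proof}
Deleting an edge from $P$ does not decrease $f$, which gives the statement on subsets. For the extension, call $X$ \emph{tight} if $|X|\le2s$ and $f(X)=0$. Since $f(X)\ge\gamma|X|-|P|$, tight sets have size less than $s$. As $f$ is submodular, the union of two tight sets is tight. So the union $X_0$ of all tight sets avoiding $x$ is tight. Since $f(X_0\cup\{x\})\ge0$, there is an unmatched neighbour $w\notin N(X_0)$ of $x$. Adding $xw$ leaves $f(X)$ unchanged if $x\in X$ or $X\subseteq X_0$, and lowers it by at most $1$ otherwise.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Near the threshold $1/2$, a digraph need not be an expander, because it may almost fall into two halves. The following notion allows for this.

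\begin{definition}
Let $0<\alpha<1$ and $\eps=\alpha/1000$. An $n$-vertex digraph with all in- and out-degrees at most $d$ is \emph{$(n,d,\alpha)$-pseudorandom} if:
\begin{enumerate}[\bfseries(P1)]
\item $e(X,Y)\ge\alpha d\min\{|X|,|Y|\}\bigl(2\max\{|X|,|Y|\}/n-1\bigr)$ whenever $|X|+|Y|\ge n$;
\item $e(X,Y)\le\eps d\max\{|X|,|Y|\}$ whenever $|X|,|Y|\le\eps^2n$;
\item for every partition $V=A\cup B$ with $|A|,|B|\ge n/3$, some edge from $A$ to $B$ is vertex-disjoint from some edge from $B$ to $A$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:pseudo}
If $1/d\ll\alpha$, then every $(n,d,\alpha)$-pseudorandom digraph is Hamiltonian.
\end{theorem}

We first deduce Theorems~\ref{thm:random} and~\ref{thm:spectral} from Theorems~\ref{thm:expander} and~\ref{thm:pseudo}. All hypotheses below are invariant under reversing the edges, so we may assume $|X|\le|Y|$ when checking (P1) or expansion.

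\begin{proof}[Proof of Theorem~\ref{thm:random}]
Put $\alpha=10^{-6}$, $\eps=\alpha/1000$ and $b=M/n$. W.h.p.\ $\delta^0(D_M)=0$ while $b<0.95\log n$. We claim that w.h.p.\ every $G=D_M$ with $b\ge0.95\log n$ has the following properties.
\begin{enumerate}[\bfseries(R1)]
\item All in- and out-degrees are at most $d:=10b$.
\item $\bigl|e(X,Y)-b|X||Y|/n\bigr|\le4n\sqrt b$ for all $X,Y$.
\item $e(X,Y)\le\eps b\max\{|X|,|Y|\}$ whenever $|X|,|Y|\le\eps^2n$.
\item Let $S$ be the set of vertices with in- or out-degree below $10^{-4}b$. If $b\ge100\log n$, then $S=\emptyset$. In any case $|S|\le n^{1/4}$, no vertex has both degrees this small, and no two vertices of $S$ are within undirected distance $4$.
\end{enumerate}
An event is at most $n^2$ times as likely in $D_M$ as in $D(n,p)$ with $p=b/(n-1)$. So a failure probability of $o(n^{-4})$ in $D(n,p)$ suffices. For (R1) and the first assertion of (R4), this follows from \eqref{eq:chernoff}. For (R2), a deviation of $3n\sqrt b$ from the mean has probability at most $2e^{-4n}$, there are $4^n$ pairs, and the mean is within $2b$ of $b|X||Y|/n$. For (R3) we may take $|X|=|Y|=s$, and the failure probability is at most
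\[
\sum_{1\le s\le\eps^2n}\Bigl(\frac{en}s\Bigr)^{2s}\Bigl(\frac{3s}{\eps n}\Bigr)^{\eps bs}\le\sum_{1\le s\le\eps^2n}(s/n)^{10s}=O(n^{-10}).
\]
Finally, under the usual coupling, w.h.p.\ all $D_M$ with $0.95\log n\le b\le100\log n$ lie between $D(n,0.9\log n/n)$ and $D(n,101\log n/n)$. In the sparser digraph a given degree is at most $0.01\log n$ with probability at most $n^{-0.8}$, and this remains true if we condition on boundedly many edges. So the expected number of vertices with such a degree is $O(n^{0.2})$. The expected number with two such degrees is at most $n^{-0.6}$. The expected number of pairs of such vertices within distance $4$ in the denser digraph is at most $n^{-0.6}(\log n)^{O(1)}$. This proves (R4).

\medskip\noindent\emph{Lower bound.} Let $\delta^0(G)\ge1$ and $C=20/\eps^2$, and let $H\subseteq G$ keep at least a $(1/2+C/\sqrt b)$-fraction of every in- and out-degree. As in \cite{Mont}, we remove the small degrees by contraction. For each $v\in S$, contract an edge of $H$ at the half of $v$ with small degree. By (R4), these edges are vertex-disjoint, and each remaining half-vertex loses at most two neighbours. The resulting digraph $H'$ has $n'=n-|S|$ vertices and $\delta^0(H')\ge4\alpha d$. We check that it is $(n',d,\alpha)$-pseudorandom.

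Property (P2) follows from (R3). Let $|X|\le|Y|$ and $|X|+|Y|\ge n'$. If $|X|\le\eps^2n'$, then at most $|X|$ vertices lie outside $Y$, and (P2) gives $e_{H'}(X,Y)\ge(4\alpha-\eps)d|X|$. Otherwise, view $X$ as a set of out-copies and $Y$ as a set of in-copies in $G$. By (R2),
\[
e_H(X,Y)\ge\Bigl(\frac12+\frac C{\sqrt b}\Bigr)e_G(X,V)-e_G(X,V\setminus Y)
\ge b|X|\Bigl(\frac{|Y|}n-\frac12\Bigr)+C\sqrt b\,|X|-8n\sqrt b.
\]
Replacing $n$ by $n'$ and discarding loops costs at most $(b+1)|S|=o(n)$. Hence
\[
e_{H'}(X,Y)\ge\frac d{20}|X|\Bigl(\frac{2|Y|}{n'}-1\Bigr)+10n\sqrt b.
\]
This proves (P1). It also gives more than $2d$ edges in each direction across any partition as in (P3). An edge from $A$ to $B$ meets at most $2d$ edges from $B$ to $A$, so (P3) holds. By Theorem~\ref{thm:pseudo}, $H'$ is Hamiltonian, and so is $H$.

\medskip\noindent\emph{Upper bound.} Among all $X,Y\subseteq V\setminus S$ of size $\lfloor n/2\rfloor+1$, choose a pair minimising
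\[
e(X,Y)-e(X,V)/2-e(V,Y)/2.
\]
Put $f(x)=d^+(x,Y)-d^+(x,V)/2$. By minimality, for $x\in X$ the value $f(x)$ is at most the average of $f$ over $V\setminus(X\cup S)$. By (R2), this average is at most $19\sqrt b$. The same argument applies to the in-degrees of the vertices of $Y$. All these degrees are at least $10^{-4}b$, so deleting the edges from $X$ to $Y$ removes at most a $(1/2+C/\sqrt b)$-fraction of any degree. Afterwards $X$ has fewer than $|X|$ out-neighbours, so there is no Hamilton cycle.

The statement on $D(n,p)$ follows by conditioning on the number of edges, since w.h.p.\ $\delta^0\ge1$ in the given range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $G$ be the host. The expander mixing lemma says that for sets $X,Z$ of sizes $xn$ and $zn$,
\begin{equation}\label{eq:mixing}
e_G(X,Z)\le n\bigl(dxz+\lambda\sqrt{x(1-x)z(1-z)}\bigr).
\end{equation}
Suppose that $\delta^0(H)\ge(d+\lambda)/2+\sigma$ with $\sigma>0$, so that $\lambda<d$. Let $|X|\le|Y|$ and $|X|+|Y|\ge n$, and put $Z=V\setminus Y$. Then $z\le x$, so the square root is at most $x(1-z)$. Thus
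\begin{equation}\label{eq:slack}
e_H(X,Y)\ge\delta^0(H)|X|-e_G(X,Z)\ge|X|\bigl(\sigma+(d-\lambda)(|Y|/n-1/2)\bigr).
\end{equation}
In case (b), $H$ is therefore a $(d,\eps)$-expander, and Theorem~\ref{thm:expander} applies.

In case (a), the squares of the singular values sum to $nd$. So $\lambda^2\ge d(n-d)/(n-1)\ge1$, and $d\ge C$ is large. We show that $H$ is $(n,d,1/4)$-pseudorandom. Property (P1) follows from \eqref{eq:slack}, and (P2) from \eqref{eq:mixing}.

Suppose that (P3) fails for $A,B$. By \eqref{eq:slack} with $\sigma=1/2$, there are at least $n/6$ edges in each direction. All edges from $A$ to $B$ meet any fixed edge from $B$ to $A$, so some vertex $v$ lies on three of them. Then $v$ lies on every edge from $B$ to $A$, and by the same reasoning on every edge from $A$ to $B$.

Let $S$ be the smaller of $A\setminus\{v\}$ and $B\setminus\{v\}$. Then $n/4\le|S|\le(n-1)/2$ and $N_H^+(S)\subseteq S\cup\{v\}$. In particular $\delta^0(H)\le|S|$, which gives $d+\lambda\le n-2$. By \eqref{eq:mixing},
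\[
\delta^0(H)\le\frac{d(|S|+1)}n+\frac{\lambda n}{4|S|}\le\frac{d+\lambda}2+\frac d{2n}+\frac\lambda{2(n-1)}<\frac{d+\lambda+1}2.
\]
Here we used that the second expression increases with $|S|$ when $|S|\ge n/4$ and $\lambda\le d/4$. This contradiction proves (P3), and Theorem~\ref{thm:pseudo} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pseudo}}

Let $D$ be $(n,d,\alpha)$-pseudorandom, so that $\delta^0(D)\ge\alpha d$. Put $\gamma=\alpha/100=10\eps$ and choose $1/d\ll\nu\ll\alpha$. In this proof $o(1)$ denotes quantities that tend to $0$ with $\nu$.

By Theorem~\ref{thm:expander}, we may assume that $D$ is not a $(d,\nu)$-expander. By (P1), the sets witnessing this have size $n/2+o(n)$. Shrinking one of them, we get a set $X_1$ of out-copies and a set $Y_2$ of in-copies with $|X_1|+|Y_2|=n$ and $e(X_1,Y_2)\le\nu dn$. Let $X_2$ and $Y_1$ be the remaining out- and in-copies, and call $X_i\cup Y_i$ the $i$th \emph{block}.

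If $X\subseteq X_i$, $Y\subseteq Y_i$ and $|X|+|Y|\ge n/2-o(n)$, then
\begin{equation}\label{eq:block}
e(X,Y)\ge2\alpha d|X||Y|/n-o(dn).
\end{equation}
Indeed, the right side of (P1) is at least $\alpha d|X|(2|Y|/n-1)$ and at least $\alpha d|Y|(2|X|/n-1)$. Apply it to $(X,Y\cup Y_2)$ if $i=1$ and to $(X\cup X_1,Y)$ if $i=2$, after adding $o(n)$ vertices, and subtract $e(X_1,Y_2)$. Inequality \eqref{eq:block} remains valid when $o(n)$ half-vertices are moved or deleted. It also shows that the set $B_0$ of half-vertices with fewer than $2\gamma d$ neighbours in their own block has size $o(n)$.

We now adjust the blocks. Let $k=|X_1|-|Y_1|=|Y_2|-|X_2|$, which is initially $0$. As long as possible, move a half-vertex to the other block by one of these rules:
\begin{enumerate}[(i)]
\item it has fewer than $\gamma d$ neighbours in its own block;
\item it has at least $2\gamma d$ neighbours in the other block, and the move decreases $|k|$.
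\end{enumerate}

\begin{claim}
The process stops after $o(n)$ moves.
\end{claim}

\begin{proof}
Consider the first $t\le\eps^2n$ moves. Let $m(v)$ be the number of moves of $v$, and let $M_j=\{v:m(v)\ge j\}$. Let $s$ count the moves by rule (i), other than first moves of members of $B_0$.

Just after any move, the moved half-vertex has at least $2\gamma d$ neighbours in its block. So before each of the $s$ counted moves, at least $\gamma d$ distinct neighbours of the half-vertex have moved since its previous move, or since the beginning. By (P2), $M_j$ spans at most $\eps d|M_j|$ edges. Hence
\[
\gamma ds\le\sum_v\sum_{u\sim v}\min\{m(u),m(v)\}\le2\eps d\sum_{j\ge1}|M_j|=2\eps dt,
\]
and $s\le t/5$. Each move changes $k$ by one, so rule (ii) is used no more often than rule (i). Thus $t\le2(t/5+|B_0|)$, which gives $t\le4|B_0|=o(n)$.
\end{proof}

Next we contract $o(n)$ vertex-disjoint edges. The aim is that afterwards $|X_i|=|Y_i|$ for both $i$, that $X_1\ne Y_1$ as sets of vertices, and that each half-vertex has at least $\gamma d/4$ neighbours in its block.

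Suppose that $k=0$. If $X_1\ne Y_1$, nothing is needed. Otherwise, contract the two edges that (P3) provides for the partition $X_1\cup X_2$. Each of the four sets loses one element, and the new vertices have their halves in different blocks.

Suppose that $k\ne0$, say $k>0$ by symmetry. By (P1), $e(X_1,Y_2)\ge\alpha dk/3$. As rule (ii) no longer applies, each vertex of $D$ lies on fewer than $4\gamma d$ of these edges. By Lemma~\ref{lem:colour}, we can $3$-colour the half-vertices so that each has at least $0.3\gamma d$ neighbours of every colour in its block. Some colour is avoided by at least $\alpha dk/9>8\gamma dk$ of the edges from $X_1$ to $Y_2$. Since $|X_1|+|Y_2|>n$, there is a vertex $v_0\in X_1\cap Y_2$. Greedily choose $k$ vertex-disjoint edges from $X_1$ to $Y_2$ that avoid $v_0$ and this colour, and contract them. The blocks are now balanced, the colour class is intact, and $v_0\in X_1\setminus Y_1$.

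For a bijection $\varphi:Y_i\to X_i$, let $D_\varphi$ be the digraph on $X_i$ with an edge $x\varphi(y)$ for each edge $xy$ of block $i$, omitting loops. We claim that $D_\varphi$ is a $(d,\eps/2)$-expander. Let $X\subseteq X_i$ and $Y\subseteq Y_i$ with $|X|+|Y|\ge|X_i|$, say with $|X|\le|Y|$. If $|X|\le\eps^2n$, then (P2) gives $e(X,Y)\ge(\gamma/4-\eps)d|X|\ge\eps d|X|$. Otherwise $|Y|\ge n/5$, and \eqref{eq:block} gives the same bound. Loops account for at most $|X|$ edges. So every $D_\varphi$ is Hamiltonian by Theorem~\ref{thm:expander}.

Apply this first to block $2$, with $\varphi$ equal to the identity on $X_2\cap Y_2$. We obtain a set $F$ of edges with exactly one leaving each vertex of $X_2$ and exactly one entering each vertex of $Y_2$. A cycle in $F$ would lie in $X_2\cap Y_2\subsetneq X_2$, and would be a shorter cycle inside the Hamilton cycle of $D_\varphi$. Hence $F$ is a spanning linear forest, with set of starts $Y_1$ and set of ends $X_1$. Let $\psi:Y_1\to X_1$ send each start to the end of its path. A Hamilton cycle of $D_\psi$ joins the paths of $F$ into a Hamilton cycle of the contracted digraph. \qed

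\subsection{Proof of Theorem~\ref{thm:expander}}

\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
For every $0<\alpha\le1/10$ there is $\mu>0$ such that, for sufficiently large $d$, every $(d,\alpha)$-expander $D$ has disjoint vertex sets $A,\Zs,\Ze$ with the following properties.
\begin{enumerate}[(i)]
\item For all $v$ and $\tau$, we have $d^\tau(v,\Zs),d^\tau(v,\Ze)\ge\alpha\mu d/2$ and $d^\tau(v,A\cup\Zs\cup\Ze)\le\alpha d/2$.
\item For every linear forest $F$ in $D-A$ with all endpoints in $\Zs\cup\Ze$, there is a directed cycle in $D$ with vertex set $V(F)\cup A$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
We may assume that $\alpha\le1/10$. Apply Lemma~\ref{lem:absorb}, and put $U=A\cup\Zs\cup\Ze$, $V'=V\setminus U$ and $K=\lfloor\alpha d/2\rfloor$. Let $X,Y\subseteq V'$ satisfy $|X|+|Y|\ge|V'|$, say with $|X|\le|Y|$. Then
\[
e(X,Y)\ge e(X,Y\cup U)-\alpha d|X|/2\ge K|X|\ge K(|X|+|Y|-|V'|).
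\]
By the max-flow min-cut theorem, $D[V']$ has a spanning subdigraph $R$ with all in- and out-degrees equal to $K$.

We split $V'$ into layers, as in \cite{Alon,FNNPS}. Let $k=\lceil8/(\alpha\mu)\rceil$. By Lemma~\ref{lem:colour}, we can colour $V'$ with $1,\dots,k$ so that each vertex has $(1\pm1/k)K/k$ in- and out-neighbours of each colour in $R$, and each vertex of $\Zs\cup\Ze$ has at most $2d/k$ in- and out-neighbours of each colour in $D$.

Give weight $k^2/((k+1)K)$ to every edge of $R$ going from some colour $j<k$ to colour $j+1$. The out-copies of colour $k$ and the in-copies of colour $1$ have total weight $0$. Every other half-vertex of $V'$ has total weight between $1-2/k$ and $1$. Raise all these totals to $1$ by spreading the deficit of an out-copy evenly over its edges to $\Ze$, and that of an in-copy evenly over its edges from $\Zs$. A vertex of $\Zs\cup\Ze$ receives weight at most
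\[
\frac{2d/k+2d/k}{\alpha\mu d/2}\le1.
\]
The bipartite matching polytope is integral, so the edges of positive weight contain a matching that covers all half-vertices of $V'$. These edges go forward in the order $\Zs,1,\dots,k,\Ze$. They therefore form a linear forest on $V\setminus A$ with all endpoints in $\Zs\cup\Ze$, where unused vertices count as trivial paths. Now apply Lemma~\ref{lem:absorb}(ii).
\end{proof}

\section{Proof of the Connecting Lemma}\label{sec:connect}

For the rest of the paper, $D$ is an $n$-vertex $(d,\alpha)$-expander and
\[
1/d\ll\mu\ll c\ll\theta\ll\rho'\ll\rho\ll1/L\ll\alpha\le1/10,
\]
where $L$ is even and $1/c$ is an integer. Recall that $n\ge\alpha d$.

\subsection{Ladders and links}

Lemma~\ref{lem:partition} gives disjoint classes with the following densities $\rho_i$.
\begin{itemize}
\item Classes $\Zs,\Ze,T$ of densities $\mu,\mu,10\mu$. Their vertices are the \emph{terminals}.
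\item A \emph{middle class} $M$ of density $\rho'$.
\item Four \emph{ladders}. Each consists of classes $W_1,\dots,W_L$, where $W_j$ has density $\rho_*(1+\alpha/10)^{1-j}$, and has a pattern $\sigma\in\{+,-\}^L$. The two \emph{directed} ladders have $\rho_*=\rho$ and patterns $(+,+,\dots)$ and $(-,-,\dots)$. The two \emph{alternating} ladders have $\rho_*=\rho'$ and patterns $(+,-,+,\dots)$ and $(-,+,-,\dots)$.
\end{itemize}
The total density is less than $\alpha/4$.

For each class $W_j$ of a ladder, define a bipartite graph $\Gamma(W_j)$ by joining certain \emph{sources} to their $\sigma(j)$-neighbours in $W_j$. For $j\ge2$ the sources are the vertices of $W_{j-1}$. For $j=1$ they are two copies of each vertex of $W_L$, together with some \emph{entry copies}. An alternating ladder has $c^{-2}$ entry copies of each terminal. A directed ladder has one entry copy of each terminal, of each vertex of $M$, and of each vertex of the alternating ladders.

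Each $\Gamma(W_j)$ satisfies the hypothesis of Lemma~\ref{lem:online} with $\gamma=\alpha/10$ and $\gamma s=5\theta n$. For $j\ge2$ this follows from (W3), since $(1+\alpha/10)^2\le1+\alpha/4$. For $j=1$ we use (W2). Every source has degree at least $\alpha\rho_*d/2$. By the choice of constants, a vertex of $W_1$ is adjacent to at most $\alpha\rho_*d/8$ copies of vertices of $W_L$ and to at most $\alpha\rho_*d/8$ entry copies. So every set of sources expands by a factor of $2$.

We use two types of \emph{links} from a first vertex $x$ to a last vertex $y$. A \emph{directed link} is a directed path. A \emph{route} has the form
\[
x\to w_1\leftarrow u_1\to w_2\leftarrow u_2\to\cdots\to w_k\leftarrow u_k\to y,
\]
with distinct internal vertices; here $x=y$ is allowed. The edges $u_jw_j$ are its \emph{backward edges}, and the others are its \emph{forward edges}.

Directed links use the directed ladders, and routes use the alternating ones. Read from $x$, a link passes one or more times through $W_1,\dots,W_L$ in the ladder whose pattern begins with $+$. Read from $y$, it does the same in the ladder whose pattern begins with $-$. The rest of its interior lies in $M$. Each step into a ladder class $W$, read in this way, is an edge of $\Gamma(W)$ once a copy of its source is specified.

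A \emph{system} is a collection of links with disjoint interiors such that these steps form a good matching in every $\Gamma(W)$. We require that routes join terminals, and that the first and last vertices of directed links are terminals or internal vertices of routes. Such a vertex is \emph{available} as a first (last) vertex for a given type if one of its entry copies in the corresponding ladder is unmatched. By Lemma~\ref{lem:online}, a route with no directed link attached to it can be deleted from a system.

\begin{lemma}[Connecting Lemma]\label{lem:connect}
For each integer $1\le q\le\theta n$ there is $\ell(q)\le c^{-1}\log(n/q)$ with $\ell(q)\equiv3\pmod4$ such that the following holds. Consider a system with at most $\theta^2n$ internal vertices, and fix a type of link. Let $X$ and $Y$ be sets of at most $q$ vertices, available as first and as last vertices respectively. Let $\mathcal F$ be a nonempty list of pairs $(X',Y')$ with $X'\subseteq X$, $Y'\subseteq Y$ and $|X'|,|Y'|\ge q/512$. Then we can add to the system a link of this type and of length $\ell(q)$, from some $x$ to some $y$, such that $(x,y)\in X'\times Y'$ for at least $c|\mathcal F|$ members of $\mathcal F$.
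\end{lemma}

\subsection{The proof}

Let $h=\lceil\log_2(\theta n/q)\rceil$. Let $J$ be the least odd integer with $(1+\alpha/5)^{J-1}\theta/512\ge1/2$, and put $L'=2J+1$. Then $\ell(q)=2L(h+1)+L'$ has the required size and residue.

Using Lemma~\ref{lem:online}, grow a tree from each vertex of $X$ in the appropriate ladder, as follows. Pass once through $W_1,\dots,W_L$. Then, $h$ times, use both copies of every current leaf to pass through the ladder again. Do the same from $Y$ in the other ladder. The trees use fewer than $2^{h+1}q\le4\theta n$ vertices of each class, so all matchings have fewer than $5\theta n$ edges throughout. The trees avoid each other and the existing links, apart from their roots, and each has $2^h$ leaves.

A \emph{bridge} is a walk of length $L'$ from a leaf of an $X$-tree to a leaf of a $Y$-tree whose internal vertices lie in $M\setminus U$, where $U$ is the part of $M$ used by the system. Its steps have signs $+,+,\dots,+$ for a directed link and $+,-,\dots,+$ for a route. There are at most $nd^{L'}$ bridges. At most $(L'+1)^2nd^{L'-1}\le cnd^{L'}$ of them repeat a vertex.

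\begin{claim}
For each $(X',Y')\in\mathcal F$, at least $2cnd^{L'}$ bridges go from a tree rooted in $X'$ to a tree rooted in $Y'$.
\end{claim}

\begin{proof}
Let $A_0$ be the set of leaves of the trees rooted in $X'$, so $|A_0|\ge\theta n/512$. Let $\tau$ be the sign of step $j+1$ of a bridge. Define $A_{j+1}$ as the set of vertices in $M\setminus U$ that are $\tau$-neighbours of at least $\theta^3d$ vertices of $A_j$. Let $a_j$ be $|A_j|/n$ divided by the density of the class containing $A_j$.

There are at most $\theta^3dn$ steps of sign $\tau$ from $A_j$ to $M\setminus(A_{j+1}\cup U)$. So all but $\theta^2n$ vertices of $A_j$ have at most $\kappa\rho'd$ $\tau$-neighbours in that set. As $|U|\le\theta^2n$, (W3) gives
\[
a_{j+1}\ge(1+\alpha/4)\min\{a_j-\theta^{3/2},1/2\}-\theta^{3/2}\ge(1+\alpha/5)\min\{a_j,1/2\}
\]
whenever $a_j\ge\theta/512$. Hence $|A_J|\ge(1+\alpha/5)\rho'n/2$.

Define $B_0,B_1,\dots$ in the same way from $Y'$, reading bridges in reverse. Then $B_{J+1}$ satisfies the same bound, and (W1) gives $|A_J\cap B_{J+1}|\ge\alpha\rho'n/10$. Each vertex of this intersection is reached at step $J$ by at least $(\theta^3d)^{L'}$ of the bridges in question. The claim follows since $c\ll\theta$.
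\end{proof}

By averaging, some bridge without repeated vertices is counted for at least $c|\mathcal F|$ members of $\mathcal F$. Together with the two tree paths leading to it, it forms the required link. Delete all other tree edges. The matchings remain good by Lemma~\ref{lem:online}. \qed

\section{Proof of the Absorbing Lemma}\label{sec:absorb}

To \emph{switch} a route is to delete its backward edges and add its forward edges. A directed path $Q$ \emph{carries} a route if it contains the backward edges $u_1w_1,\dots,u_kw_k$ in this order. The next observation lets us merge many paths at once without creating a cycle.

\begin{lemma}\label{lem:switch}
Let $Q$ be a directed path from $a$ to $b$, and let $F$ be a linear forest disjoint from $Q$, each of whose paths is labelled \emph{low} or \emph{high}. Suppose that $Q$ carries routes with disjoint interiors from $x_i$ to $y_i$ for $1\le i\le t$. Suppose also that the $x_i$ are distinct ends of low paths and the $y_i$ are distinct starts of high paths. Then switching these routes in $F\cup Q$ gives a linear forest on the same vertex set. Its ends are $b$ and the ends of $F$ other than the $x_i$. Its starts are $a$ and the starts of $F$ other than the $y_i$.
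\end{lemma}

\begin{proof}
The only degrees that change are the out-degrees of the $x_i$ and the in-degrees of the $y_i$, which rise from $0$ to $1$. List the low paths, then $Q$, then the high paths. Every old and new edge goes forward in this order, so there is no cycle.
\end{proof}

We build a system in \emph{levels}, starting with the empty system and $Z=\Zs\cup\Ze$. Each level has a set $Z$ of at most $m$ terminals, where $m$ is a power of two, and produces a set $Z_{\rm next}$ of at most $m/2$ terminals for the next level. Initially $m=m_0$ is the least power of two with $m_0\ge|Z|$, so $m_0\le5\mu n$. The levels continue while $m\ge128$. We check at the end that the Connecting Lemma is always applicable.

\medskip\noindent\textbf{Constructing a level.}
Put $g=m/128$. Choose disjoint sets $Z',Z''$, each consisting of $16g$ unused vertices of $T$, and let $Z^*=Z\cup Z'\cup Z''$. A family of routes is \emph{joining} if, for all disjoint $X',Y'\subseteq Z^*$ of size $g$, it contains a route from $X'$ to $Y'$.

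\begin{claim}\label{claim:joining}
We can add a joining family of at most $3m/c$ routes of length $\ell(2m)$, in which each terminal is the first vertex of at most $\Delta:=768/c$ routes and the last vertex of at most $\Delta$ routes.
\end{claim}

\begin{proof}
Add the routes one at a time. Let $X$ (respectively $Y$) consist of the vertices of $Z^*$ used fewer than $\Delta$ times as a first (last) vertex in this family. During the first $3m/c$ steps, each of these sets misses at most $3m/(c\Delta)=g/2$ vertices of $Z^*$. Apply Lemma~\ref{lem:connect} with $q=2m$ to the list of $(X'\cap X,Y'\cap Y)$, over all pairs $(X',Y')$ not yet joined. This is allowed since $g/2=q/512$. Each step joins a $c$-fraction of the remaining pairs, and $3^{2m}(1-c)^{3m/c}<1$.
\end{proof}

Add seven such families $\mathcal R_1,\dots,\mathcal R_7$. For $X\subseteq Z$, let $N(X)$ be the set of vertices of $Z'$ reached from $X$ by a route of $\mathcal R_6$. Let $B'\subseteq Z$ be a largest set with $|B'|\le15g$ and $|N(B')|\le|B'|$. Then $|B'|<g$, since otherwise the joining property would give $|N(B')|>15g$. By maximality, $|N(X)|\ge|X|$ for all $X\subseteq Z\setminus B'$ with $|X|\le14g$. Define $B''$ symmetrically for the routes of $\mathcal R_7$ from $Z''$ to $Z$, and put $B=B'\cup B''$.

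Delete from the seven families all routes whose first or last vertex is in $B$. The joining property still holds for subsets of $Z^*\setminus B$, and Hall's theorem gives:
\begin{itemize}
\item[$(*)$] any set of at most $14g$ vertices of $Z\setminus B$ can be matched into $Z'$ by routes of $\mathcal R_6$, and can be matched from $Z''$ by routes of $\mathcal R_7$.
\end{itemize}

For each $i\le7$ we now build a path $Q_i$ that carries all routes of $\mathcal R_i$. These routes have the same number $k$ of backward edges. For each $j\le k$, regard their $j$th backward edges as a linear forest. While this forest has $t\ge2$ paths, apply Lemma~\ref{lem:connect} with $q=\lfloor t/2\rfloor$ and $\mathcal F=\{(X,Y)\}$, where $X$ consists of the ends of $q$ paths and $Y$ of the starts of $q$ others. The resulting directed link merges two paths. This leaves one path for each $j$.

Choose unused $a_i,b_i\in T$. Join $a_i$, these $k$ paths in order, and $b_i$ by directed links with $q=1$. The result is $Q_i$, and it contains all internal vertices of the routes of $\mathcal R_i$. Finally, put
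\[
Z_{\rm next}=Z'\cup Z''\cup B\cup\{a_1,b_1,\dots,a_7,b_7\}.
\]
This set has size at most $34g+14\le m/2$. Let $A_m=Z'\cup Z''\cup V(Q_1)\cup\dots\cup V(Q_7)$.

\begin{claim}\label{claim:level}
If $F$ is a linear forest disjoint from $A_m$ with all endpoints in $Z$, then there is a linear forest on $V(F)\cup A_m$ with all endpoints in $Z_{\rm next}$.
\end{claim}

\begin{proof}
We apply Lemma~\ref{lem:switch} with $Q_1,\dots,Q_7$ in turn. Let $f$ be the current number of ends in $Z$, so initially $f\le128g$. During the first five rounds, $f$ is also the number of starts in $Z$.

Before round $i\le5$, at most four starts lie outside $Z$. So there are $t\ge f-2g-4$ paths with both endpoints in $Z\setminus B$. Label $\lfloor t/2\rfloor$ of them low and another $\lfloor t/2\rfloor$ high, and take a maximal matching from their low ends to their high starts by routes of $\mathcal R_i$. By the joining property it has at least $t/2-g$ routes. Label the other paths arbitrarily and switch these routes. The new value of $f$ is at most $f/2+2g+2$. After five rounds, therefore, $f\le8g+4\le14g$.

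In round $6$, label all current paths low and add the vertices of $Z'$ as trivial high paths. By $(*)$ we can switch routes so that no end remains in $Z\setminus B$. In round $7$, label all current paths high and add the vertices of $Z''$ as trivial low paths. There are still at most $14g$ starts in $Z\setminus B$, and $(*)$ removes them too.
\end{proof}

\noindent\textbf{The last step.}
After the final level we have a set $Z$ of at most $64$ terminals. We finish with absorbers of the kind used in \cite{FNNPS}. For each ordered pair $(x,y)\in Z^2$, including $x=y$, add a route from $x$ to $y$ of length $\ell(1)$. Its number $k$ of backward edges is odd, because $\ell(1)\equiv3\pmod4$. Using directed links with $q=1$, join all these backward edges into a directed cycle $Q$ that visits the edges of one route in order, then those of the next route, and so on.

Let $P$ be a path from $y$ to $x$ that is disjoint from $Q$. Switching the route from $x$ to $y$ replaces the segment of $Q$ between $u_1$ and $w_k$ by
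\[
u_1\to w_2\cdots u_3\to w_4\cdots u_k\to y\,P\,x\to w_1\cdots u_2\to w_3\cdots u_{k-1}\to w_k .
\]
This path covers the old segment and $P$. Different pairs use disjoint segments. Hence $Q$ can absorb every linear forest that is disjoint from it and has all endpoints in $Z$.

\medskip\noindent\textbf{The construction can be carried out.}
The levels use at most $\sum_m(m/4+14)\le m_0\le|T|$ vertices of $T$. Every value of $q$ is at most $3m_0/c\le\theta n$.

No vertex is the first vertex of two directed links or the last vertex of two. A terminal may receive routes at the level where it lies in $Z'\cup Z''$. At a level where it lies in $Z$, either it belongs to $B$ and its new routes are deleted, or it does not belong to $Z_{\rm next}$. So at any time it is the first (last) vertex of at most $14\Delta+64<c^{-2}$ routes. All vertices are therefore available when needed.

It remains to count internal vertices, with implicit constants depending only on $c$. Each family at level $m$ has $k=O(\log(n/m))$ layers of backward edges, and
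\[
\sum_{q\le3m/c}\ell(q)=O(m\log(n/m)).
\]
So the level uses $O(m\log^2(n/m))$ internal vertices. The last step uses $O(\log^2n)$. Summing over the powers of two up to $m_0$ gives
\[
O(\mu\log^2(1/\mu)\,n+\log^2n)\le\theta^2n,
\]
as Lemma~\ref{lem:connect} requires.

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $A$ be the union of $V(Q)$ and all the sets $A_m$. These sets are pairwise disjoint and avoid $\Zs\cup\Ze$. They lie in the classes chosen in Section~\ref{sec:connect}, whose total density is less than $\alpha/4$, so (i) follows from (W2). Given $F$ as in (ii), apply Claim~\ref{claim:level} at each level in turn, and absorb the resulting forest into $Q$. This gives a directed cycle with vertex set $V(F)\cup A$.
\end{proof}

\end{document}
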